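\documentclass[12pt,reqno]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[margin=1.1in]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\numberwithin{equation}{section}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\OS}{\mathcal{O}_S}
\newcommand{\I}{\mathcal{I}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\fd}{\mathfrak{d}}
\newcommand{\eps}{\varepsilon}
\newcommand{\tg}{\widetilde{g}}
\newcommand{\sumflat}{\sideset{}{^\flat}\sum}
\newcommand{\sumstar}{\sideset{}{^*}\sum}
\DeclareMathOperator*{\Res}{Res}

\begin{document}

\title[Patterson's bias for theta functions of every degree]{Patterson's bias for theta functions of every degree \\ via the large sieve}
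\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove unconditionally that the Fourier coefficients of Kubota's theta function of degree $n\geq4$ are biased at primes, over every number field containing the $n$-th roots of unity. Their smoothed sum over primes of norm about $X$ has exact order $X^{1-1/(2n)}/\log X$, with an explicit constant. For $n=3$ these coefficients are Gauss sums and the statement is Patterson's conjecture. For $n\geq4$ we use no formula for their values.

The starting point is an expression for each coefficient as a character sum of square-root length. For $n\geq5$ the optimal large sieve then suffices. For $n=4$ its non-orthogonality is an obstruction, which we overcome by an inverse theorem for the large sieve.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $n\geq3$, and let $K$ be a number field containing the $n$-th roots of unity. Kubota \cite{Kub} constructed theta functions on the $n$-fold cover of $\mathrm{SL}_2$ over $K$ as residues of Eisenstein series. Their Fourier coefficients $\tau(m)$ are residues of Dirichlet series of Gauss sums.

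For $n=3$ and $K=\Q(\zeta_3)$, Patterson \cite{Pat77} showed that at a prime $\pi$ the coefficient is the conjugate of the normalized cubic Gauss sum $\tg(\pi)$. He went on to conjecture \cite{Pat78} that
\begin{equation}\label{patterson}
\sum_{N(\pi)\leq X}\tg(\pi)\sim c\,\frac{X^{5/6}}{\log X}
\end{equation}
for an explicit $c>0$, which would account for the bias observed by Kummer. Heath-Brown and Patterson \cite{HBP} found cancellation in this sum, and Heath-Brown \cite{HB00} came within $X^\eps$ of the predicted size. Dunn and Radziwi{\l\l} \cite{DR} proved a smoothed form of \eqref{patterson} under the Generalized Riemann Hypothesis (GRH). An unconditional proof appears in the recent preprint \cite{OAIa}. These works rely on the fact that $\tau(m)$ is a Gauss sum, and so is twisted multiplicative.

For $n\geq4$ the Hecke relations do not determine $\tau(\pi)$ \cite{KP,Suz}. Conjectures for its square have been made when $n=4$ \cite{EP} and $n=6$ \cite{BH}. Averages over all indices are more accessible. De Faveri, Dunn, and Hoffstein \cite{DDH} showed by the Rankin--Selberg method that the quartic coefficients are large in mean square along squarefree indices, and deduced that the quartic large sieve is not perfectly orthogonal. De Faveri \cite{dF} then proved the upper bound for the large sieve that they conjectured, for all $n$. These results do not reach prime indices. We know of no earlier published proof, for any $n\geq4$, that $\tau(\pi)\neq0$ for infinitely many primes.

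\subsection{Results}\label{sec:results}

We establish the analogue of \eqref{patterson} for the theta function of every degree $n\geq4$.

Fix a finite set $S$ of places of $K$ containing the infinite places, the divisors of $n$, and the places ramified over $\Q$, such that the ring $\OS$ of $S$-integers is principal. Put
\[
K_S=\prod_{v\in S}K_v,\qquad U=\OS^\times,\qquad \I=(\OS\setminus\{0\})/U^n,\qquad \G=K_S^\times/K_S^{\times n}.
\]
For $c\in\I$, let $[c]$ be its class in the finite group $\G$, let $N(c)=\#(\OS/c\OS)$, and let $\chi_c=(\frac{\cdot}{c})_n$ be the power residue symbol. Let $e$ be the restriction to $K_S$ of the standard additive character of $\mathbb{A}_K/K$. For $m\in\I$ and $\eta\in\G$, Kubota's Dirichlet series is
\[
\psi(m,s;\eta)=\sum_{\substack{c\in\I\\ [c]=\eta}}\frac{g(m,c)}{N(c)^s},\qquad\text{where}\qquad g(m,c)=\sum_{x\bmod c}\chi_c(x)e\Big(\frac{mx}{c}\Big).
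\]
The normalized theta coefficients are
\[
\tau(m;\eta)=N(m)^{1/(2n)}\Res_{s=1+1/n}\psi(m,s;\eta).
\]
For $K=\Q(i)$, the quartic coefficients of \cite{DDH} are finite sums of these, multiplied by $N(m)^{-1/8}$.

Call a character $\omega$ of $\G$ \emph{compatible} with $\eta$ if $\omega(\upsilon)=\chi_c(\upsilon)$ for all $\upsilon\in U$ and $[c]=\eta$. Such characters exist by reciprocity. For them, $\omega(m)\tau(m;\eta)$ depends only on the ideal $(m)$. Let $\zeta_S$ be the zeta function of $\OS$, let $\rho$ be its residue at $1$, and let $\gamma(w,\omega)$ be the product of Tate's local gamma factors over $S$. The Mellin transform of $W$ is denoted by $\widetilde W$.

\begin{theorem}[Bias of theta coefficients at primes]\label{thm:main}
Let $n\geq4$, let $\omega$ be compatible with $\eta$, and let $W\in C_c^\infty(0,\infty)$. Then for every $R>0$,
\[
\sum_{(\pi)\ \mathrm{prime}}\omega(\pi)\tau(\pi;\eta)\log N(\pi)\,W\Big(\frac{N(\pi)}{X}\Big)=\mathfrak{c}\,\widetilde W\big(1-\tfrac1{2n}\big)X^{1-\frac1{2n}}+O\Big(\frac{X^{1-\frac1{2n}}}{(\log X)^R}\Big),
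\]
where
\begin{equation}\label{constant}
\mathfrak{c}=\frac{\rho\,\omega(\eta)\,\gamma(1-\frac1n,\overline\omega)}{n^{|S|+1}\,\zeta_S(2)}\neq0.
\end{equation}
If the Hecke $L$-functions of $K$ of order dividing $n$ have no zeros in a fixed half-plane $\Re(s)>\sigma_0$ with $\sigma_0<1$, then the error term is $O(X^{1-\frac1{2n}-\delta})$ for some $\delta>0$.
\end{theorem}

The simplest case is $\eta=1$ and $\omega=1$, where $\mathfrak{c}$ is positive. Zero-free half-planes of the kind in the last sentence are the subject of the preprints \cite{OAIb,Liu}. The first assertion does not depend on them.

\begin{corollary}[Non-vanishing at primes]\label{cor:nonvanishing}
Let $n\geq4$, $\eta\in\G$, and $\eps>0$. For large $X$, there are $\gg_\eps X^{1-1/n-\eps}$ prime ideals $(\pi)$ of norm at most $X$ with $\tau(\pi;\eta)\neq0$.
\end{corollary}

The quartic case of Theorem \ref{thm:main} requires a converse to the construction of \cite{DDH}. There the term $A^{1-1/n}B^{2/n}$ of the large sieve is attained, for $n\in\{3,4\}$, by taking Gauss sums as coefficients. We show that a sequence can only attain it by correlating with twisted Gauss sums. Write $\tg(b)=g(1,b)N(b)^{-1/2}$.

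\begin{theorem}[Inverse large sieve theorem]\label{thm:inverse}
Let $n\geq3$, $\eps>0$, $1\leq B\ll A$, and $Y\geq1$. Let $\beta$ be supported on squarefree $b\in\I$ in a single class of $\G$, with $N(b)\asymp B$. Then
\begin{multline*}
\sum_{N(a)\leq A}\Big|\sum_b\beta_b\chi_b(a)\Big|^2\ll_\eps A^\eps\Big(A+A^{1-\frac2n}B^{\frac3n}+\frac{A^{1-\frac1n}B^{\frac2n}}{Y^{1/n}}\Big)\|\beta\|_2^2\\
+A^{1-\frac1n+\eps}B^{\frac2n-1}Y^{1-\frac1n}\Delta^2,
\end{multline*}
where $\Delta$ is the supremum of
\begin{equation}\label{Delta}
N(\fd)^{1/2}\Big|\sum_{b:\ \fd\mid b}\beta_b\,\tg(b)\,\overline{\chi_{b/\fd}}(kv^n)\Big(\frac{N(b)}{B}\Big)^z\Big|
\end{equation}
over $k,v\in\I$ with $N(k)\leq Y$ and $N(v)\leq A$, ideals $\fd$ with $\fd^2\mid k$, and complex $z$ with $|\Re z|\leq1$ and $|\Im z|\leq A^\eps$.
\end{theorem}

The closest precedent is the cubic dispersion estimate of \cite{DR}, which assumes GRH.

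\subsection{What remains open}

Patterson's conjecture can be generalized in a second direction, by summing the Gauss sums of order $n\geq4$ over primes. We do not prove the conjectured asymptotic for that sum; see \cite{DDHL} for the quartic case. We also do not remove the smooth weight from Theorem \ref{thm:main}.

\section{The conditional argument and discussion of the proof}

\subsection{The argument under GRH}

The series $\psi(m,s;\eta)$ has conductor $N(m)$, so its residue can be computed from about $N(m)^{1/2}$ of its coefficients. This has been used for numerical work \cite{EP,BH}. Ignoring classes, Proposition \ref{prop:short} gives a formula of the shape
\begin{equation}\label{sketch}
\tau(\pi)\approx\frac{\kappa}{N(\pi)^{1/(2n)}}+\sum_{1<N(c)\leq N(\pi)^{1/2}}\frac{\tg(c)\overline{\chi_c}(\pi)}{N(c)^{1/2}}\Big(\frac{N(c)}{N(\pi)^{1/2}}\Big)^{1/n}.
\end{equation}
The first term is the bias. Under GRH each character has square-root cancellation over primes, so the other terms contribute $O(X^{3/4+\eps})$. This is smaller than $X^{1-1/(2n)}$ for every $n\geq3$.

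\subsection{Removing GRH}

We need the terms with $N(c)\asymp C$ in \eqref{sketch} to satisfy
\[
\sum_{N(c)\asymp C}\tg(c)\sum_{N(\pi)\asymp X}\overline{\chi_c}(\pi)\log N(\pi)=o(XC^{1/2-1/n}).
\]
After decomposing the primes, consider a bilinear sum in which both variables and $c$ have norm $X^{1/2}$. The large sieve of \cite{dF} bounds it by $X^{1+1/(2n)+\eps}$, while the target is $X^{5/4-1/(2n)}$. This is enough for $n\geq5$. For $n=4$ the exponents coincide, unbalanced ranges are worse, and by \cite{DDH} the large sieve cannot be improved.

We therefore apply Theorem \ref{thm:inverse} twice. On one side of the bilinear sum the coefficients are a convolution, which cannot correlate with quartic Gauss sums by the quadratic large sieve. On the other side we use the factor $\tg(c)$ in \eqref{sketch}. It cancels the Gauss sum in \eqref{Delta} and leaves an ordinary character sum. This misses some configurations, such as four smooth variables of size $X^{1/4}$, and for those we bound a fourth moment beyond the large sieve.

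Both Theorem \ref{thm:inverse} and the fourth moment bound come from a positive kernel that is reproduced by Poisson summation. The quadratic case of this kernel is due to Jiang, Lau, and Tang \cite{JLT}. Enlarging the family before applying Poisson summation is an idea used by Heath-Brown \cite{HB95}; see also \cite{Li,dF}.

\section{Notation}

\subsection{Number fields}

Put $u=[U:U^n]$. Then $u=n^{|S|}$ and $|\G|=u^2$, by the unit theorem and the product formula \cite[Lemma 2.2]{BH}. Arithmetic variables range over $\I$, and $\fd$ ranges over ideals of $\OS$. Each ideal has $u$ generators in $\I$, and we fix one when needed. The symbols $\sum^*$ and $\sum^\flat$ restrict to squarefree and to $n$-th power free elements, respectively.

The reciprocity law reads
\begin{equation}\label{recip}
\chi_c(a)=\langle a,c\rangle\,\chi_a(c),
\end{equation}
where $\langle\cdot,\cdot\rangle$ is the bilinear pairing on $\G$ given by the Hilbert symbols at $S$. It satisfies $\langle-a,a\rangle=1$. We detect classes using the characters $\omega$ of $\G$.

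If $\omega\chi_c$ is nontrivial on $U$, then its sum against any function of the ideal vanishes. Otherwise it is a Hecke character whose conductor has norm $\ll N(c)$. It is principal only if $\omega=1$ and $(c)$ is an $n$-th power.

\subsection{Gauss sums}

Write $g(c)=g(1,c)$. We have $|\tg(c)|=\mu^2(c)$ and
\begin{equation}\label{twisted}
g(ab)=\langle b,a\rangle\,\chi_b(a)^2g(a)g(b).
\end{equation}
Moreover $g(m,c)=\overline{\chi_c}(m)g(c)$ if $(m,c)=1$ or if $c$ is squarefree.

\subsection{Asymptotic inequalities}

Implied constants may depend on $n,K,S,R,\eps$ and on fixed weights. The value of $\eps>0$ may change between occurrences, and is ultimately small compared with all numerical exponents. All lengths are $X^{O(1)}$. A quantity is \emph{negligible} if it is $O_R(X^{-R})$ for every $R$. A weight $V$ is \emph{inert} if it is smooth, supported in a fixed compact subset of $(0,\infty)$, and $V^{(j)}\ll_jX^{j\eps}$. Mellin integrals of inert weights can be truncated at height $X^\eps$ with negligible error.

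\section{Poisson summation and large sieves}

\subsection{Poisson summation}

The lattice $\OS\subset K_S$ is self-dual for $e$. With $\widehat\phi(y)=\int\phi(x)e(xy)\,dx$, the gamma factor is defined by Tate's local functional equation \cite{Tate}
\[
Z(\widehat\phi,\overline\omega|\cdot|^{1-w})=\gamma(w,\omega)Z(\phi,\omega|\cdot|^w).
\]
It is holomorphic with polynomial growth for $\Re w<1$, nonzero for $0<\Re w<1$, and of modulus one for $\Re w=\frac12$. Also $\gamma(w,1)$ vanishes to order $|S|\geq2$ at $w=0$.

\begin{lemma}[Poisson summation]\label{lem:poisson}
Let $f$ be a function modulo $q$, invariant under multiplication by $U^n$, and put $\widehat f(k)=\sum_{x\bmod q}f(x)e(-kx/q)$. For $V\in C_c^\infty(0,\infty)$,
\begin{multline}\label{poisson}
\sum_hf(h)\omega(h)V\Big(\frac{N(h)}H\Big)=\mathbf 1_{\omega=1}\,u\rho\,\widetilde V(1)H\frac{\widehat f(0)}{N(q)}\\
+\frac{\omega(q)H}{N(q)}\sum_k\widehat f(k)\overline\omega(k)\check V\Big(\frac{N(k)H}{N(q)}\Big),
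\end{multline}
where, for any $\sigma<1$,
\begin{equation}\label{check}
\check V(y)=\frac1{2\pi i}\int_{(\sigma)}\widetilde V(w)\gamma(w,\overline\omega)y^{w-1}\,dw.
\end{equation}
If $\omega=1$, we may also take $V\in C_c^\infty[0,\infty)$ constant near $0$.
\end{lemma}

\begin{proof}
For a Schwartz--Bruhat function $\phi$ on $K_S$ and $y\in K_S^\times$,
\[
\sum_{h\in\OS}f(h)\phi(hy)=\frac{1}{N(q)|y|}\sum_{k\in\OS}\widehat f(k)\,\widehat\phi\Big(\frac{k}{qy}\Big).
\]
Integrate against $\overline\omega(y)|y|^w$ over $K_S^\times/U^n$, as in \cite{Tate}. It follows that $L(w)=\sum_{h\in\I}f(h)\omega(h)N(h)^{-w}$ is holomorphic apart from a simple pole at $w=1$, with residue $\mathbf 1_{\omega=1}u\rho\widehat f(0)/N(q)$, and that
\[
L(w)=\gamma(w,\overline\omega)\,\omega(q)N(q)^{-w}\sum_{k\in\I}\widehat f(k)\overline\omega(k)N(k)^{w-1}\qquad(\Re w<0).
\]
Mellin inversion gives \eqref{poisson}. If $\omega=1$ then $L(0)=0$, so a simple pole of $\widetilde V$ at $0$ contributes nothing.
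\end{proof}

If $V$ is inert and $f\ll X^{O(1)}$, then the terms with $N(k)>X^\eps N(q)/H$ are negligible. In particular, the whole sum over $k$ is negligible when $H>X^\eps N(q)$.

\subsection{Large sieves}

Put
\[
\Xi(A,B)=A+B+A^{1-1/n}B^{2/n}+A^{2/n}B^{1-1/n}.
\]
De Faveri's theorem \cite[Theorem 1.1]{dF} states that for $n\geq3$,
\begin{equation}\label{LS}
\sumflat_{N(a)\leq A}\Big|\sumflat_{N(b)\leq B}\beta_b\chi_b(a)\Big|^2\ll(AB)^\eps\,\Xi(A,B)\|\beta\|_2^2.
\end{equation}
His characters differ from our symbols by multiplying $a$ by one of finitely many units, so the two formulations are equivalent. For $n=4$, the quadratic large sieve \cite{HB95,GL} gives \eqref{LS} for $\chi_b^2$, with $a,b$ squarefree and $A+B$ in place of $\Xi(A,B)$. By \eqref{recip} we may replace $\chi_b(a)$ by $\chi_a(b)$, or by a conjugate, in these bounds.

Suppose that $\alpha_m\ll X^\eps$ is supported on $N(m)\ll M$. Write $m=m_0v^n$ with $m_0$ being $n$-th power free, and apply Minkowski's inequality in $v$. This gives
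\begin{equation}\label{LS1}
\sumflat_{N(a)\leq A}\Big|\sum_m\alpha_m\chi_a(m)\Big|^2\ll X^\eps M\,\Xi(A,M).
\end{equation}
Decomposing $a$ in the same way, we get
\begin{equation}\label{LS2}
\sum_{N(a)\leq A}\Big|\sum_m\alpha_m\chi_a(m)\Big|^2\ll X^\eps M\big(\Xi(A,M)+A^{1/n}M\big).
\end{equation}

Finally, if $M\gg X^{1/3}$ and $C\ll X^{1/10}$, then for any $\alpha$ supported on $N(m)\asymp M$,
\begin{equation}\label{LS3}
\sumstar_{N(c)\leq C}\Big|\sum_m\alpha_m\chi_c(m)\Big|^2\ll M\|\alpha\|_2^2.
\end{equation}
Indeed, in the smoothed dual form the terms with $(c)\neq(c')$ are negligible by Lemma \ref{lem:poisson}, since $\chi_c\overline{\chi_{c'}}$ has mean zero.

\section{A short formula for theta coefficients}

\subsection{Kubota's Dirichlet series}

We use the following result of Kubota, Kazhdan--Patterson \cite{KP}, and Eckhardt--Patterson \cite{EP}. See also \cite[Theorem 1]{BB} and \cite[Theorem 2.4, (3.1), (3.10)]{BH}. Put
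\[
Z(m,x;\eta)=\zeta_S(1+nx)\psi(m,1+x;\eta),\qquad G(x)=\Big(\frac{\Gamma(nx)}{\Gamma(x)}\Big)^{[K:\Q]/2}.
\]
Then $Z$ continues to a meromorphic function of finite order, whose only possible singularity is a simple pole at $x=1/n$. It satisfies
\begin{equation}\label{FE}
Z(m,x;\eta)=N(m)^{-x}\frac{G(-x)}{G(x)}\prod_{v\in S,\ v\nmid\infty}(1-q_v^{nx-1})^{-1}\sum_{\eta'\in\G}P_{\eta\eta'}(x)Z(m,-x;\eta').
\end{equation}
Here $q_v$ is the size of the residue field. Each $P_{\eta\eta'}$ is a finite linear combination of functions $a^x$ with $a>0$, and depends on $m$ only through $[m]$. By the Phragm\'en--Lindel\"of principle, $Z$ is bounded polynomially in $N(m)$ and $|x|$ in vertical strips, away from the pole.

\subsection{The formula}

We fix $\eta$ for the rest of this section.

\begin{prop}[Short formula]\label{prop:short}
For $\xi,\xi'\in\G$ there is a function $F_{\xi\xi'}(x)$, holomorphic apart from at most a simple pole at $x=-1/n$ and $O(e^{-|\Im x|^2/2})$ at large heights in vertical strips, such that
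\begin{equation}\label{short}
\tau(m;\eta)=\sum_c\frac{g(m,c)}{N(c)}V_{[m][c]}\Big(\frac{N(c)}{N(m)^{1/2}}\Big),\qquad V_{\xi\xi'}(y)=\frac1{2\pi i}\int_{(2)}F_{\xi\xi'}(x)y^{-x}\,dx.
\end{equation}
The terms with $c$ a unit sum to $\kappa([m])N(m)^{-1/(2n)}+O(N(m)^{-1})$, for some function $\kappa$ on $\G$.
\end{prop}

\begin{proof}
Let $\Theta(x)=nx\,e^{x^2-1/n^2}$, which is odd and has $\Theta(1/n)=1$. Then
\[
\zeta_S(2)\,\tau(m;\eta)=\frac1{2\pi i}\Big(\int_{(2)}-\int_{(-2)}\Big)Z(m,x;\eta)N(m)^{x/2}\Theta(x)\,dx.
\]
In the second integral, replace $x$ by $-x$ and apply \eqref{FE}. The product over $v$ restores the missing Euler factors of $\zeta_S(1+nx)$. Expanding the Dirichlet series gives \eqref{short}, with
\[
F_{[m]\xi'}(x)=\frac{\Theta(x)}{\zeta_S(2)}\Big(\mathbf 1_{\xi'=\eta}\,\zeta_S(1+nx)+\frac{G(x)\zeta_K(1+nx)}{G(-x)}P_{\eta\xi'}(-x)\Big).
\]

The zero of $\Theta$ cancels the pole at $x=0$, and $1/G$ is entire. The poles of $G$ lie among the points $-j/n$ with $j\geq1$, and have order $[K:\Q]/2$. Since $K$ is totally imaginary, $\zeta_K(1-j)$ vanishes to that order for $j\geq2$, and to order one less for $j=1$. So $F$ has the stated properties. For a unit $c$ we have $g(m,c)=N(c)=1$, and the last claim follows by moving the contour to the left.
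\end{proof}

Moving the contour to the right shows that, for $N(m)\asymp X$, the terms with $N(c)>X^{1/2+\eps}$ are negligible.

\subsection{The constant}

We compute $\kappa$ by averaging over all indices, which avoids any need for the functions $P_{\eta\eta'}$.

\begin{lemma}[Size of the bias]\label{lem:constant}
If $\omega$ is compatible with $\eta$, then $|\G|^{-1}\sum_{\xi\in\G}\omega(\xi)\kappa(\xi)=\mathfrak{c}$.
\end{lemma}

\begin{proof}
Denote the average by $\kappa_0$, and fix $W\in C_c^\infty(0,\infty)$ with $\widetilde W(1-1/n)=1$. We evaluate
\[
T=\sum_m\omega(m)N(m)^{-1/(2n)}\tau(m;\eta)W\Big(\frac{N(m)}X\Big)
\]
in two ways. First insert \eqref{short}. If $c$ is not a unit then $m\mapsto g(m,c)$ has mean zero modulo $c$, so these terms are negligible by Lemma \ref{lem:poisson}. Therefore
\begin{equation}\label{T1}
T\sim u\rho\,\kappa_0X^{1-1/n},
\end{equation}
in the sense that the difference is $o(X^{1-1/n})$.

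Next fix $V\in C_c^\infty(0,\infty)$ with $\widetilde V(1/n)=1$, and let $C$ be a large fixed power of $X$. Mellin inversion and a shift to $\Re x=1/(2n)$ give, for $N(m)\asymp X$,
\[
\sum_{[c]=\eta}\frac{g(m,c)}{N(c)}V\Big(\frac{N(c)}C\Big)=C^{1/n}\big(N(m)^{-1/(2n)}\tau(m;\eta)+O(X^{-1})\big).
\]
Insert this in $T$ and apply Lemma \ref{lem:poisson} to $f(m)=g(m,c)$, for which $\widehat f(k)=N(c)\chi_c(k)$. We obtain
\[
T=\frac{\omega(\eta)X}{C^{1/n}}\sum_k\overline\omega(k)\langle k,\eta\rangle\sum_{[c]=\eta}\frac{\chi_k(c)}{N(c)}V\Big(\frac{N(c)}C\Big)\check W\Big(\frac{N(k)X}{N(c)}\Big)+O(1).
\]

Only $N(k)\leq CX^{-1/2}$ matters. For these $k$, Lemma \ref{lem:poisson} evaluates the sum over $c$ by its first term. That term vanishes unless $k=\upsilon v^n$ with $\upsilon\in U/U^n$. In this case $\chi_k$ has mean $\varphi(v)/N(v)$, and $\overline\omega(k)\langle k,\eta\rangle=1$ by compatibility. Summing over $\upsilon$ and the ideal $(v)$, and using $|\G|=u^2$ and \eqref{check}, we find
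\[
T=\frac{\omega(\eta)\rho}{2\pi i\,C^{1/n}}\int_{(0)}\widetilde W(w)\gamma(w,\overline\omega)\widetilde V(1-w)X^wC^{1-w}\frac{\zeta_S(n-nw)}{\zeta_S(n+1-nw)}\,dw+O(1).
\]
Move the contour to $\Re w=1-1/(2n)$, crossing only the pole at $w=1-1/n$. This gives
\[
T=\frac{\omega(\eta)\rho^2\gamma(1-\frac1n,\overline\omega)}{n\,\zeta_S(2)}X^{1-1/n}+O(1).
\]
Comparison with \eqref{T1} proves the lemma.
\end{proof}

\section{A self-dual kernel and the inverse theorem}

\subsection{The kernel}

Let $\beta$ be supported on squarefree $b$ in a single class, with $N(b)\asymp B$. Define
\[
\cN_\beta(H)=\sum_{N(h)\leq H}\ \sum_{\fd^2\mid h}N(\fd)\Big|\sum_{b:\ \fd\mid b}\beta_b\chi_{b/\fd}(h)\Big|^2.
\]
This is increasing in $H$, and the terms with $\fd=(1)$ form the usual large sieve sum.

\begin{lemma}[Self-duality]\label{lem:dual}
Put $\beta^z_b=\overline{\beta_b\tg(b)}\,(N(b)/B)^z$. For $H\geq1$,
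\[
\cN_\beta(H)\ll H\|\beta\|_2^2+X^\eps\frac HB\sup_{|\Re z|\leq1,\ |\Im z|\leq X^\eps}\cN_{\beta^z}\Big(\frac{X^\eps B^2}H\Big).
\]
\end{lemma}

\begin{proof}
For $b,b'$ in the support, write $b=db_1$ and $b'=db_2$ with $(b_1,b_2)=1$. Then $[b_1]=[b_2]$. The coefficient of $\beta_b\overline{\beta_{b'}}$ in the term indexed by $h$ is
\[
\mathcal K_{b,b'}(h)=\chi_{b_1}(h)\overline{\chi_{b_2}}(h)\,\phi_d(h),\qquad \phi_d(h)=\prod_{\mathfrak p\mid d}\big(\mathbf 1_{\mathfrak p\nmid h}+N(\mathfrak p)\mathbf 1_{\mathfrak p^2\mid h}\big).
\]
For each $h$ this is a positive semidefinite kernel in $b,b'$. We claim that, modulo $q=bb'$,
\begin{equation}\label{selfdual}
\widehat{\mathcal K}_{b,b'}(k)=g(b)\overline{g(b')}\;\overline{\mathcal K_{b,b'}(k)}.
\end{equation}

Modulo $\mathfrak p^2$, the transforms of $1$, $\mathbf 1_{\mathfrak p\mid h}$, and $\mathbf 1_{\mathfrak p^2\mid h}$ are $N(\mathfrak p)^2\mathbf 1_{\mathfrak p^2\mid k}$, $N(\mathfrak p)\mathbf 1_{\mathfrak p\mid k}$, and $1$. Hence $\widehat{\phi_d}=N(d)\phi_d$ modulo $d^2$. By the Chinese remainder theorem,
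\[
\widehat{\mathcal K}_{b,b'}(k)=N(d)\,\overline{\mathcal K_{b,b'}(k)}\cdot\chi_{b_1}(-b_2)\overline{\chi_{b_2}}(b_1)\cdot\chi_{b_1}(d)^2g(b_1)\,\overline{\chi_{b_2}(d)^2g(b_2)}.
\]
The middle factor is $\langle-b_2,b_1\rangle=1$. By \eqref{twisted}, the last factor multiplied by $N(d)=|g(d)|^2$ is $g(b)\overline{g(b')}$. This proves \eqref{selfdual}.

Now majorize the condition $N(h)\leq H$ by $V(N(h)/H)$, where $V\geq0$ is fixed and equal to $1$ on $[0,1]$, and apply Lemma \ref{lem:poisson}. Since $\mathcal K_{b,b'}(0)=N(b)\mathbf 1_{(b)=(b')}$, the first term of \eqref{poisson} contributes $O(H\|\beta\|_2^2)$. The second contributes
\[
H\sum_k\sum_{b,b'}\frac{\beta_b\tg(b)\,\overline{\beta_{b'}\tg(b')}}{N(bb')^{1/2}}\,\overline{\mathcal K_{b,b'}(k)}\,\check V\Big(\frac{N(k)H}{N(bb')}\Big).
\]
Truncate at $N(k)\leq X^\eps B^2/H$. Then separate $b$ from $b'$ by \eqref{check} with $\sigma=1-\eps$, and truncate the integral at height $X^\eps$. The conjugate of the resulting sum over $b,b'$ is the form $\mathcal K(k)$ evaluated at two sequences $\beta^z$ and $\beta^{\overline z}$, times a factor $O(X^\eps/B)$. The Cauchy--Schwarz inequality for this form completes the proof.
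\end{proof}

\subsection{Proof of Theorem \ref{thm:inverse}}

Apply Lemma \ref{lem:dual} with $X=H=A$, and put $H'=A^\eps B^2/A$. In $\cN_{\beta^z}(H')$, write $h=kv^n$ and $k=d^2h_0$, where $d$ generates $\fd$ and $h_0$ is $n$-th power free. Given $k$, there are $O((H'/N(k))^{1/n})$ choices for the ideal $(v)$. So the terms with $N(k)\leq Y$ contribute
\[
\ll A^\eps H'^{1/n}Y^{1-1/n}\Delta^2.
\]

For the other terms, fix $\fd$ of norm $D$ and restrict to $N(h_0)\asymp J$, where $Y\ll JD^2\ll H'$. Then $J\ll A^\eps B/D$. For each $v$ we apply \eqref{LS} to the sums over $h_0$ and $b/d$. The contribution is
\begin{multline*}
\ll A^\eps D\Big(\frac{H'}{JD^2}\Big)^{1/n}\Big(\frac BD+J^{2/n}\Big(\frac BD\Big)^{1-1/n}\Big)\sum_{\fd\mid b}|\beta_b|^2\\
\ll A^\eps\big(BH'^{1/n}Y^{-1/n}+B^{1-1/n}H'^{2/n}\big)\sum_{\fd\mid b}|\beta_b|^2.
\end{multline*}
Sum over $\fd$ by the divisor bound and over dyadic $J$. Multiplying by $A/B$ gives the theorem.\qed

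\section{$L^2$-bounds for quartic character sums}

In this section $n=4$. We use the following decomposition twice. Given $m_1,m_2$, write $m_i=b_ir_i$, where $r=r_1r_2$ is the squarefull part of $m_1m_2$ and the $r_i$ are fixed generators. Then $b=b_1b_2$ is squarefree and coprime to $r$. We have
\begin{equation}\label{squarefull}
\sum_{r_1,r_2}N(r)^{-1/2}\ll X^\eps.
\end{equation}
So Minkowski's inequality reduces a mean square bound to the case of fixed $r_1,r_2$ and fixed classes.

\subsection{Convolutions}

\begin{lemma}[Large sieve for convolutions]\label{lem:conv}
Let $\alpha=\alpha_1*\alpha_2$, where $\alpha_i\ll X^\eps$ is supported on norms $\asymp M_i$. Suppose that $M_1\leq M_2$ and $M=M_1M_2\ll C$. Then
\[
\sum_{N(c)\leq C}\Big|\sum_m\alpha_m\chi_c(m)\Big|^2\ll X^\eps M\big(C+C^{1/2}M^{3/4}+C^{3/4}M^{1/2}M_1^{-1/4}\big).
\]
\end{lemma}

\begin{proof}
Fix $r_1,r_2$ and the classes of $b_1,b_2$. Put $B=M/N(r)$ and
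\[
\beta_b=\mu^2(b)\mathbf 1_{(b,r)=1}\sum_{b_1b_2=b}\alpha_1(b_1r_1)\alpha_2(b_2r_2),
\]
so that $\|\beta\|_2^2\ll X^\eps B$.

In \eqref{Delta}, write $\fd=(d_1d_2)$ and $b_i=d_ib_i'$. By \eqref{twisted}, the sum becomes $O(X^\eps)$ bilinear forms in squarefree $b_1',b_2'$ with kernel $\chi_{b_1'}(b_2')^2$. Both lengths are $\ll M_2$, and their product is $\asymp B/N(\fd)$. The quadratic large sieve gives $\Delta^2\ll X^\eps BM_2$, and trivially $\Delta^2\ll X^\eps B^2$.

Thus $\Delta^2\ll X^\eps B^2/Y$ for $Y=\max(1,B/M_2)$. Theorem \ref{thm:inverse} now gives
\[
\sum_{N(c)\leq C}\Big|\sum_b\beta_b\chi_b(c)\Big|^2\ll X^\eps B\big(C+C^{1/2}B^{3/4}+C^{3/4}B^{1/2}Y^{-1/4}\big).
\]
Since $B^{1/2}Y^{-1/4}\leq(BM_2)^{1/4}\leq M^{1/2}M_1^{-1/4}$, the lemma follows from \eqref{recip} and \eqref{squarefull}.
\end{proof}

\subsection{A bilinear sum with Gauss sums}

\begin{lemma}[Bilinear estimate]\label{lem:bilinear}
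Let $10^{-4}\leq\theta\leq0.17$ and $X^{2/5}\leq C\leq X^{1/2+\eps}$. Put $A=X^{1/2-\theta}$ and $B=X^{1/2+\theta}$. Let $\alpha$ be as in Lemma \ref{lem:conv}, with $M\asymp A$ and $M_1=X^\nu$. Let $\alpha'_b\ll X^\eps$ be supported on $N(b)\asymp B$, and let $V$ be inert. Then
\[
\cS=\sum_{[c]=\eta}\tg(c)V\Big(\frac{N(c)}C\Big)\sum_{a,b}\alpha_a\alpha'_b\,\overline{\chi_c}(ab)
\]
satisfies
\[
|\cS|^2\ll X^{2-\theta/20+\eps}C^{1/2}\big(1+X^{(6\theta-1)/8}+X^{(\theta-\nu)/4}\big).
\]
\end{lemma}

\begin{proof}
Put
\[
\beta_c=\mathbf 1_{[c]=\eta}\,\overline{\tg(c)}\,\overline V\Big(\frac{N(c)}C\Big)\sum_a\overline{\alpha_a}\chi_c(a),\qquad Y=X^{\theta/5}.
\]
Apply Cauchy--Schwarz in $b$, and then Theorem \ref{thm:inverse} to $\beta$. Both $B$ and $B^{1/2}C^{3/4}$ are $\ll B^{3/4}C^{1/2}Y^{-1/4}$ in our range. Hence
\begin{equation}\label{afterCS}
|\cS|^2\ll X^\eps B^{7/4}\big(C^{1/2}Y^{-1/4}\|\beta\|_2^2+C^{-1/2}Y^{3/4}\Delta^2\big).
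\end{equation}
Lemma \ref{lem:conv}, with $X^{1/2+\eps}$ in place of $C$, gives
\[
\|\beta\|_2^2\ll X^{1/4+\eps}A^{7/4}\big(1+X^{(6\theta-1)/8}+X^{(\theta-\nu)/4}\big).
\]
So the first term of \eqref{afterCS} is acceptable.

The Gauss sums cancel in \eqref{Delta}. Writing $c=dc'$ and $D=N(\fd)$, we must bound
\begin{equation}\label{Deltabil}
X^\eps D^{1/2}\sum_{N(a)\ll A}\Big|\sum_{[dc']=\eta}\mu^2(c')\mathbf 1_{(c',dv)=1}\chi_a(c')\overline{\chi_k}(c')V_1\Big(\frac{N(c')D}C\Big)\Big|,
\end{equation}
where $V_1$ is inert and $N(k)\leq Y$. The function $\chi_a\overline{\chi_k}$ has mean zero modulo $ak$ for all but $O(A^{1/4})$ values of $a$. These exceptions contribute $O(X^\eps A^{1/4}C)$.

For the other $a$, expand $\mu^2(c')\mathbf 1_{(c',dv)=1}=\sum_{(f)\mid c'}\lambda(f)$. Here $|\lambda|\leq1$, and $\lambda$ is supported on products of a divisor of $dv$ and a square. Thus $\sum_f|\lambda(f)|N(f)^{-1/2}\ll X^\eps$. For fixed $f$, the remaining sum has length $L=C/(DN(f))$. If $L>X^\eps AY$, it is negligible by Lemma \ref{lem:poisson}. Otherwise, Cauchy--Schwarz and \eqref{LS2} bound the sum over $a$ by $X^\eps A^{1/2}L^{1/2}(AY)^{5/8}$.

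Since $C\leq A^{7/4}$, we conclude from \eqref{Deltabil} that
\[
\Delta^2\ll X^\eps\big(A^{1/2}C^2+A^{9/4}CY^{5/4}\big)\ll X^\eps A^{9/4}CY^{5/4}.
\]
The second term of \eqref{afterCS} is therefore $\ll X^{2+\eps}C^{1/2}(A/B)^{1/4}Y^2=X^{2-\theta/10+\eps}C^{1/2}$.
\end{proof}

\subsection{A fourth moment}

For an inert weight $V$ and a character $\omega$ of $\G$, put
\[
\B(c;M)=M^{-1/2}\sum_m\omega(m)\chi_c(m)V\Big(\frac{N(m)}M\Big).
\]
The large sieve bounds the fourth moment of $\B$ with exponent $5/4$. We only need a small improvement.

\begin{lemma}[Fourth moment]\label{lem:fourth}
For all $M$ and $C$, we have $\sum^*_{1<N(c)\leq C}|\B(c;M)|^4\ll X^\eps C^{6/5}$.
\end{lemma}

\begin{proof}
\noindent\textbf{Step 1: shortening the sum.}
Suppose that $M>C^{1/2}$. Apply Lemma \ref{lem:poisson} to $f=\chi_c$, partition the dual sum smoothly, and use \eqref{check} with $\sigma=\frac12$. Up to a negligible error, this bounds $|\B(c;M)|$ by $X^\eps$ times an average of terms $|\B(c;M')|$ with other inert weights and $M'\leq X^\eps C^{1/2}$. The averaging measure does not depend on $c$.

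After enlarging $C$ by a factor $X^\eps$, we may thus assume that $M\leq C^{1/2}$. By \eqref{LS1}, any product of such sums with total length $\ll X^\eps C^{9/10}$ has mean square sum $\ll X^\eps C^{6/5}$. So we may also assume that $M>C^{9/20}$.

\medskip\noindent\textbf{Step 2: removing the double pole.}
Let $E=C^{1/10}$. By Step 1, the product $\B(c;ME)\B(c;M/E)$ is acceptable, since its first factor can be shortened. It remains to treat
\[
\B(c;M)^2-\B(c;ME)\B(c;M/E)=\frac1M\sum_{m_1,m_2}\omega\chi_c(m_1m_2)\,\Phi(N(m_1),N(m_2)),
\]
where
\[
\Phi(y_1,y_2)=V\Big(\frac{y_1}M\Big)V\Big(\frac{y_2}M\Big)-V\Big(\frac{y_1}{ME}\Big)V\Big(\frac{y_2E}M\Big).
\]
The Mellin transform of $\Phi$ is
\begin{equation}\label{Phi}
\widetilde V(s_1)\widetilde V(s_2)M^{s_1+s_2}(1-E^{s_1-s_2}).
\end{equation}

Fix $r_1,r_2$ and a class $\xi$. Put $B=M^2/N(r)\leq C$ and
\[
\beta_b=\mu^2(b)\mathbf 1_{(b,r)=1}\mathbf 1_{[b]=\xi}\sum_{b_1b_2=b}\Phi(N(b_1r_1),N(b_2r_2)).
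\]
By \eqref{squarefull}, it suffices to show that $\sum^*_{N(c)\leq C}|\sum_b\beta_b\chi_b(c)|^2\ll X^\eps BC^{6/5}$. If $B\leq C^{9/10}$ this follows from \eqref{LS}, so assume that $B>C^{9/10}$.

\medskip\noindent\textbf{Step 3: two applications of Poisson summation.}
Apply Lemma \ref{lem:dual} to $\cN_\beta(C)$, enlarge the dual range to $X^\eps BC^{1/5}$, and apply the lemma again. The Gauss sums cancel, and we get
\[
\cN_\beta(C)\ll X^\eps C^{6/5}\Big(B+\frac1B\sup_z\cN_{\beta'}(H)\Big),\qquad H=X^\eps BC^{-1/5}.
\]
Here $\beta'_b=\beta_b(N(b)/B)^z$, with $|\Re z|\leq2$ and $|\Im z|\leq X^\eps$. This sequence has the same form as $\beta$, with the inert weight $V(y)y^z$ in place of $V(y)$. It is therefore enough to prove that $\cN_\beta(H)\ll X^\eps B^2$.

\medskip\noindent\textbf{Step 4: the shorter family.}
Fix $h$ and $\fd^2\mid h$. Write $\fd=(d_1d_2)$ with $d_i\mid b_i$, and put $M_i=M/N(r_id_i)$, so that $M_1M_2=B/N(\fd)$. Use \eqref{recip}, detect the class by characters $\omega'$, and apply Mellin inversion. Then $\sum_{\fd\mid b}\beta_b\chi_{b/\fd}(h)$ is a combination, with bounded coefficients, of $O(X^\eps)$ integrals
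\[
\int_{(2)}\int_{(2)}\widetilde V(s_1)\widetilde V(s_2)M_1^{s_1}M_2^{s_2}(1-E^{s_1-s_2})L(s_1,\omega'\chi_h)L(s_2,\omega'\chi_h)\mathcal E(s_1,s_2)\,ds_1\,ds_2.
\]
The Euler product $\mathcal E$ imposes the squarefree and coprimality conditions. It is holomorphic and $O(X^\eps)$ for $\Re s_i\geq\frac12+\eps$. We move both contours to these lines.

The approximate functional equation and \eqref{LS1} give
\[
\sum_{N(h)\leq H}|L(\tfrac12+\eps+it,\omega'\chi_h)|^4\ll X^\eps H^{5/4}\qquad(|t|\leq X^\eps).
\]
To see this, remove the fourth power part of $h$, which changes $L$ by a factor $O(X^\eps)$, and note that $L^2$ has length $X^\eps H$. Hence the shifted integrals contribute $O(X^\eps BH^{5/4})$ to $\cN_\beta(H)$.

Poles occur only for the $O(H^{1/4})$ values of $h$ that generate a fourth power. The double residue at $s_1=s_2=1$ vanishes, by the last factor in \eqref{Phi}. Each single residue is $\ll X^\eps(M_1M_2)^{1/2}(ME)^{1/2}$. Altogether
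\[
\cN_\beta(H)\ll X^\eps B\big(H^{5/4}+H^{1/4}ME\big)\ll X^\eps B\big(B+C^{4/5}\big)\ll X^\eps B^2.\qedhere
\]
\end{proof}

\section{Proof of Theorem \ref{thm:main}}

The theorem follows from the next estimate, in which $\Lambda$ is the von Mangoldt function of $\OS$.

\begin{prop}[Character sums over primes]\label{prop:primes}
Let $n\geq4$, let $\eta\in\G$, and let $\omega$ be any character of $\G$. Let $V$ and $W$ be smooth, supported in a fixed compact subset of $(0,\infty)$, with $j$-th derivatives $\ll_j(\log X)^j$. For $1\leq C\leq X^{1/2+\eps}$ and every $R>0$,
\[
\cS:=\sum_{\substack{[c]=\eta\\ N(c)>1}}\tg(c)V\Big(\frac{N(c)}C\Big)\sum_m\Lambda(m)\omega(m)\overline{\chi_c}(m)W\Big(\frac{N(m)}X\Big)\ll\frac{XC^{1/2-1/n}}{(\log X)^R}.
\]
Given a zero-free half-plane as in Theorem \ref{thm:main}, we may replace $(\log X)^R$ by $X^\delta$ for some $\delta>0$.
\end{prop}

\begin{proof}[Deduction of Theorem \ref{thm:main}]
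Sum over prime elements $\pi\in\I$, which multiplies the sum in the theorem by $u$, and insert \eqref{short}. By the prime ideal theorem for the characters of $\G$ and Lemma \ref{lem:constant}, the terms with $c$ a unit give $u$ times the stated main term, with an acceptable error. The constant is nonzero because $\gamma(w,\overline\omega)\neq0$ for $0<\Re w<1$.

Truncate the other terms at $N(c)\leq X^{1/2+\eps}$. Then $(\pi,c)=1$, so $g(\pi,c)=N(c)^{1/2}\tg(c)\overline{\chi_c}(\pi)$. Fix the classes of $\pi$ and $c$, and make a smooth dyadic partition $N(c)\asymp C$. Move the integral in \eqref{short} to $\Re x=-1/n+1/\log X$. On this line $\int|F|\ll\log X$, and the range $|\Im x|>\log X$ is negligible.

Each dyadic piece is then
\[
\ll(\log X)\,C^{-1/2}\Big(\frac C{X^{1/2}}\Big)^{1/n}\big(\sup|\cS|+CX^{1/2+\eps}\big),
\]
where the supremum is over sums as in Proposition \ref{prop:primes}, and the last term accounts for prime powers. Applying the proposition and summing over $C$ proves both assertions.
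\end{proof}

\begin{proof}[Deduction of Corollary \ref{cor:nonvanishing}]
Separate variables as above and apply \eqref{LS}. Since $\Xi(X,C)\ll X^{1+\eps}$ for $C\leq X^{1/2+\eps}$, we obtain $\sum_{N(\pi)\asymp X}|\tau(\pi;\eta)|^2\ll X^{1+\eps}$. The corollary follows from Theorem \ref{thm:main} and Cauchy--Schwarz.
\end{proof}

We now prove Proposition \ref{prop:primes}. Let $R'$ be large in terms of $R$.

\subsection{Case 1: $C\leq(\log X)^{R'}$}

For squarefree $c$ that is not a unit, $\omega\overline{\chi_c}$ is not principal. The claim follows from the Siegel--Walfisz theorem for Hecke characters \cite{Gol} and partial summation. Given a zero-free half-plane, we have instead $\cS\ll CX^{\sigma_0+\eps}$. This saves a power of $X$ for all $C\leq X^{(1-\sigma_0)/2}$.

\subsection{Decomposition of the primes}

For larger $C$, apply Heath-Brown's identity \cite{HB82} of order $2000$ to $\Lambda$. Make a smooth dyadic partition of each variable, and separate the variables in $W$ by Mellin inversion. At the cost of a factor $(\log X)^{O(1)}$ independent of $R'$, it suffices to bound
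\[
\cS'=\sum_{[c]=\eta}\tg(c)V\Big(\frac{N(c)}C\Big)\prod_{i}\Big(\sum_m\alpha_i(m)\overline{\chi_c}(m)\Big).
\]
There are $O(1)$ factors. Each $\alpha_i$ is bounded and supported on $N(m)\asymp X^{x_i}$, where $x_1\geq x_2\geq\dots\geq0$ and $\sum x_i=1$. If $x_i>0.001$, then $\alpha_i(m)=\omega(m)V_i(N(m)/X^{x_i})$ with $V_i$ inert, and we call this factor \emph{smooth}.

If $x_1>2/3$, the first factor is negligible by Lemma \ref{lem:poisson}. Otherwise some subsum $a$ of the $x_i$ lies in $[1/3,2/3]$. We use this subsum to group the factors into two in Cases 2 and 3.

\subsection{Case 2: $(\log X)^{R'}<C\leq X^{1/10}$}

Cauchy--Schwarz, \eqref{LS3}, and standard bounds for moments of divisor functions give $\cS'\ll X(\log X)^{O(1)}$. This suffices because $C^{1/2-1/n}\geq C^{1/4}$. It saves a power of $X$ as soon as $C$ exceeds a fixed power of $X$.

\subsection{Case 3: $C>X^{1/10}$, and either $n\geq5$ or $C\leq X^{2/5}$}

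Write $C=X^t$. Cauchy--Schwarz and \eqref{LS1} give
\[
|\cS'|^2\ll X^{1+\eps}\,\Xi(C,X^a)\,\Xi(C,X^{1-a})\ll X^{2+f(a,t)+\eps}C^{1-2/n},
\]
where
\[
f(a,t)=\ell(a,t)+\ell(1-a,t)-1-\big(1-\tfrac2n\big)t
\]
and
\[
\ell(a,t)=\max\big(a,\ t,\ (1-\tfrac1n)a+\tfrac2nt,\ \tfrac2na+(1-\tfrac1n)t\big).
\]
The function $f$ is convex, symmetric under $a\mapsto1-a$, non-increasing in $n$, and zero for $t=0$. Direct evaluation gives
\[
f(\tfrac13,\tfrac12)=-\tfrac1{30}\quad(n=5),\qquad f(\tfrac13,\tfrac25)=-\tfrac1{30}\quad(n=4).
\]
By convexity, $f(a,t)\leq-t/15+O(\eps)$ throughout this case. So we save a power of $X$. This completes the proof for $n\geq5$.

\subsection{Case 4: $n=4$ and $C>X^{2/5}$}

We must show that $|\cS'|^2\ll X^{2-\delta}C^{1/2}$ for some $\delta>0$.

Suppose first that $x_1+x_2\geq0.47$. Then the first factor is smooth. Group it with the second factor if that is also smooth. This group has length $A\geq X^{0.469}$. By Lemma \ref{lem:fourth} and Cauchy--Schwarz, its mean square sum over $c$ is $\ll X^\eps AC^{6/5}$. The other factors have total length $\ll X^{0.531}$, and $\Xi(C,X^{0.531})\ll X^{0.399}C^{1/2}$. Hence
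\[
|\cS'|^2\ll X^{1+\eps}C^{6/5}X^{0.399}C^{1/2}\ll X^{1.999+\eps}C^{1/2}.
\]

Suppose now that $x_1+x_2<0.47$. Put $s_j=x_1+\dots+x_j$, and let $j$ be maximal with $s_j\leq\frac12-10^{-4}$. Then $j\geq2$, and $\theta=\frac12-s_j$ satisfies
\[
10^{-4}\leq\theta<10^{-4}+x_{j+1}\leq10^{-4}+x_j.
\]
Since $x_j\leq s_j/2$, we also have $\theta<\frac16+10^{-4}$. We apply Lemma \ref{lem:bilinear} with $\alpha$ the convolution of the first $j$ factors. It remains to split these factors into two groups.

If $\theta\geq0.01$, let the shorter group be the $j$-th factor, so that $\nu=x_j$. The bracket in Lemma \ref{lem:bilinear} is then $\ll X^{10^{-4}}$, whereas $\theta/20\geq5\cdot10^{-4}$.

If $\theta<0.01$, then $s_j>0.49$. Let $i$ be minimal with $s_i\geq0.01$. Either $i=1$ or $s_i<0.02$, so $s_i<0.47$. Splitting after the $i$-th factor gives $\nu=\min(s_i,s_j-s_i)\geq0.01>\theta$. The bracket is then $O(1)$, and we save $X^{\theta/20}$.

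In each case we save a fixed power of $X$. This proves Proposition \ref{prop:primes}, and with it Theorem \ref{thm:main}.\qed

\end{document}
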